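\documentclass[11pt]{article}
\usepackage{a4,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Tube}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\SD}{\sqrt{\Delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GW}{G^\omega}
\newcommand{\gv}{\mathrm{gv}}

\begin{document}
\title{Smooth vectors for representations of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
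\maketitle

\begin{abstract}
\noindent We prove G\r{a}rding's theorem for the diffeomorphism group of a closed manifold: every continuous representation on a reflexive Banach space has a dense space of smooth vectors. Haar measure is replaced by compactly supported measures on the analytic diffeomorphisms, which are built from a function of the Laplacian. As a second application we show that the continuous cohomology of the group of analytic circle diffeomorphisms is generated by the Euler and Godbillon--Vey classes. This answers a question from Navas' problem list.
\end{abstract}

\section{Introduction}

A representation $(\pi,E)$ of a Lie group $G$ is called \emph{smooth} if the vectors $v$ with smooth orbit map $g\mapsto\pi(g)v$ form a dense subspace $E^\infty$. This is the condition under which $\pi$ can be studied through the Lie algebra.

In finite dimensions it is automatic. G\r{a}rding \cite{garding} observed that
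$$\Pi(f)v=\int_G f(g)\,\pi(g)v\ dg$$
is a smooth vector for every test function $f$, and Nelson \cite{nelson} obtained analytic vectors by taking for $f$ the heat kernel. The factorization theorems of Dixmier--Malliavin \cite{dixmal} and of Gimperlein--Kr\"otz--Lienau \cite{gkl} say that all smooth, respectively analytic, vectors are finite sums of such convolutions.

These arguments need Haar measure. In infinite dimensions the conclusion can fail, even for unitary representations of Banach--Lie groups \cite{bn,neeb}. For diffeomorphism groups, smoothness has therefore been imposed as a hypothesis or verified for special classes of representations. We show that it follows from continuity.

\begin{thm}\label{Main}
Let $M$ be a closed smooth manifold. Every continuous representation of $\Diff(M)$ on a reflexive Banach space is smooth. In particular, every continuous unitary representation of $\Diff(M)$ is smooth.
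\end{thm}

It follows that continuous projective unitary representations are smooth as well, and that an irreducible unitary representation is continuous in the $C^l$--topology for some finite $l$ (Corollaries \ref{FiniteOrder} and \ref{Projective}).

The closest earlier result known to us is due to Shimomura \cite{shimomura}. Using Shavgulidze's quasi-invariant measures on $C^l$--diffeomorphisms \cite{shav}, he obtained smooth vectors for those unitary representations which extend continuously to diffeomorphisms of some finite class $C^l$. The extension is needed to integrate against these measures, and in Theorem \ref{Main} it is not available. Positive energy representations for $M=S^1$ are treated in \cite{zellner}. For Heisenberg groups over nuclear spaces see \cite{heger}.

A second classical use of Haar measure is to make continuous cocycles smooth, and so to compute continuous cohomology from the Lie algebra \cite{vanest,hm}. Navas \cite[Section 11]{navas} asks whether the continuous cohomology of the group $\Diff^\omega_+(S^1)$ of orientation preserving analytic circle diffeomorphisms is generated by the Euler class $e$ and the Godbillon--Vey class $\gv$. The answer is yes.

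\begin{thm}\label{Cohomology}
For the analytic topology on $\Diff_+^\omega(S^1)$,
$$H^*_{\mathrm{cont}}(\Diff^\omega_+(S^1),\R)\ =\ \R[e,\gv]/(e\cdot\gv),\qquad \deg e=\deg\gv=2.$$
\end{thm}

Both proofs use an elementary form of an identity from \cite{gkl}. There the identity
$$\alpha_s(z)\cosh(sz)+\beta_s(z)=1$$
is evaluated at the square root of the Laplacian of the group. The operator $\cosh(s\SD)$ can be applied to an analytic vector, while $\alpha_s(\SD)$ and $\beta_s(\SD)$ are convolutions with analytic kernels. The group $\Diff(M)$ has no Laplacian, so we move the identity to the Lie algebra. We embed $M$ in a flat torus, where one may take $\alpha_s(z)=1/\cosh(sz)$ and $\beta_s=0$. The operator $\alpha_s(\SD)$ carries a product measure on Fourier coefficients to a measure on vector fields which are holomorphic in a tube of radius $s$. The factorization
\begin{equation}\label{KeyId}
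Y=\alpha_s(\SD)\,\big(\cosh(s\SD)\,Y\big)
\end{equation}
shows that this measure is differentiable along every vector field $Y$ which is holomorphic in a slightly larger tube.

Translation in the group differs from translation in the Lie algebra by a quadratic error. We pass this error on to the next factor of an infinite product of independent random diffeomorphisms, defined on shrinking tubes. The result, Theorem \ref{Kernel}, is a measure on the group with derivative bounds that are polynomial in the radius. Theorem \ref{Main} follows by convolving such measures along a geometric sequence of radii and taking a weak limit.

Several ingredients are borrowed. Differentiable measures, and integration by parts along shifts which depend only on earlier variables, are standard in stochastic analysis \cite{bogachev}. Infinite convolution products appear in \cite{dixmal}, and the passage from analytic estimates at all scales to smooth ones goes back to Moser \cite{moser}. Theorem \ref{Cohomology} is proved in Section \ref{Related} along the lines of van Est. It requires a comparison of analytic and smooth Gelfand--Fuks homology, which we prove in the appendix by the diagonal filtration of Gelfand and Fuks. For holomorphic vector fields on Riemann surfaces compare \cite{kawazumi}.

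\section{Basic Notions}

Let $G=\Diff(M)$ with the $C^\infty$--topology. It is a Fr\'echet--Lie group whose Lie algebra $\g$ consists of the smooth vector fields. A \emph{representation} on a real or complex Banach space $E$ is a continuous linear action $G\times E\to E$. A map on $G$ is \emph{smooth} if, in charts, all iterated directional derivatives exist and are jointly continuous.

We write $\varphi_X^t$ for the flow of $X$ and $h^*X=(Dh)^{-1}\cdot(X\circ h)$, so that $\varphi^t_X\circ h=h\circ\varphi^t_{h^*X}$. The \emph{logarithmic derivative} of a path $g_t$ is the vector field $Y_t$ with $\dot g_t=Dg_t\cdot Y_t$.

\subsection{Differentiable measures}

Let $\M(G)$ be the convolution algebra of finite signed Borel measures with compact support, with total variation norm $\|\cdot\|$. It acts on a representation by $\Pi(\lambda)v=\int\pi(g)v\,d\lambda(g)$.

A \emph{cylinder function} is a function $f(h)=F(h(x_1),\dots,h(x_l))$ with $x_i\in M$ and $F\in C^\infty(M^l)$. These functions form an algebra which separates points. They are therefore dense in $C(Q)$ for every compact $Q\subset G$. The algebra is stable under left and right translations and under
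$$(Xf)(h)=\frac{d}{dt}\Big|_{t=0}f(\varphi_X^t\circ h)\qquad(X\in\g).$$
We call $\lambda\in\M(G)$ \emph{differentiable along} $X$ if there is a measure $X\lambda\in\M(G)$ such that
$$\int Xf\ d\lambda=\int f\ d(X\lambda)$$
for all cylinder functions $f$. The measure $X\lambda$ is unique and depends linearly on $X$.

\begin{lem}\label{Rules}
Whenever the derivatives on the right exist,
$$X(\lambda*\lambda')=(X\lambda)*\lambda',\qquad X(\delta_h*\lambda)=\delta_h*\big((h^*X)\lambda\big),$$
and for every vector $v$ of a representation
\begin{equation}\label{Integrated}
\pi(\varphi_X^t)\Pi(\lambda)v-\Pi(\lambda)v=\int_0^t\pi(\varphi_X^\tau)\,\Pi(X\lambda)v\ d\tau .
\end{equation}
\end{lem}
\begin{proof}
The operator $X$ commutes with right translations, and left translation by $h$ intertwines it with $h^*X$. This gives the first two formulas. The identity
$$\delta_{\varphi_X^t}*\lambda-\lambda=\int_0^t\delta_{\varphi_X^\tau}*X\lambda\ d\tau$$
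holds on cylinder functions. By density it holds on all continuous functions, and in particular on the matrix coefficients of $v$.
\end{proof}

\subsection{Analytic vector fields}

By Whitney's theorem we may assume that $M$ is an analytic submanifold of $\T^d=\R^d/2\pi\Z^d$. Set
$$\Tube_r=\{z\in\C^d/2\pi\Z^d\mid |\operatorname{Im}z|<r\}.$$
Let $\Hol_r$ be the Banach space of bounded holomorphic maps $\Tube_r\to\C^d$ which are real on $\T^d$, with supremum norm $\|\cdot\|_r$. Let $\g_r\subset\Hol_r$ be the subspace of vector fields which are tangent to $M$ at the points of $M$.

Analytic functions on a closed analytic submanifold extend analytically to the ambient manifold \cite{cartan,grauert}. Hence there is an analytic matrix function $p$ on $\T^d$ such that, for $x\in M$, $p(x)$ is the orthogonal projection onto $T_xM$. Fix $r_0\le1$ such that $p$ is bounded and holomorphic on $\Tube_{r_0}$. For $r\le r_0$, multiplication by $p$ maps $\Hol_r$ to $\g_r$, and $pY=Y$ on $M$ for $Y\in\g_r$.

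Let $\widehat G$ be the group of analytic diffeomorphisms of $\T^d$ which preserve $M$, with the $C^\infty$--topology. Our measures will live on $\widehat G$. Their derivatives always refer to their images under the restriction map $\widehat G\to G$. Unless stated otherwise, constants $c,C>0$ depend only on the data fixed so far.

\begin{lem}\label{Flow}
Let $0<s<s+\delta\le r_0$, and let $u\in\Hol_{s+\delta}$ have norm $\|u\|\le c\delta$. For $0\le\tau\le1$ the flow $\varphi^\tau=\varphi^\tau_{pu}\in\widehat G$ maps $\Tube_s$ into $\Tube_{s+\delta/2}$. On $\Tube_s$ it satisfies
$$|\varphi^\tau-\id|\le C\|u\|,\qquad|D\varphi^\tau-1|\le C\delta^{-1}\|u\|.$$
Moreover, $\|(\varphi^\tau)^*Y-Y\|_s\le C\delta^{-1}\|u\|\,\|Y\|_{s+\delta}$ for all $Y\in\Hol_{s+\delta}$.
\end{lem}
\begin{proof}
The field $pu$ is bounded by $C\|u\|$, so for small $c$ the orbits stay in $\Tube_{s+\delta/2}$. There Cauchy's inequality bounds $D(pu)$ by $C\delta^{-1}\|u\|$ and $DY$ by $2\delta^{-1}\|Y\|_{s+\delta}$. The estimates follow from Gronwall's lemma and the mean value theorem.
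\end{proof}

\section{Measures on analytic vector fields}

Let $\Delta$ be the nonnegative Laplacian of $\T^d$. Enumerate as $(\psi_i)_{i\in\N}$ the real Fourier basis of vector fields, which consists of the coordinate fields multiplied by $\cos(k\cdot x)$ or $\sin(k\cdot x)$. Let $k_i\in\Z^d$ be the frequency of $\psi_i$. Then $\SD\,\psi_i=|k_i|\psi_i$ and $\|\psi_i\|_s\le\cosh(s|k_i|)$.

Fix a smooth probability density $\rho$ supported in $(-1,1)$, and let $\Prob$ be the corresponding product measure on the compact cube $\Omega=[-1,1]^\N$. For $s,\eta>0$ and $\alpha_s(z)=1/\cosh(sz)$ define
$$u_{s,\eta}(t)=\eta\ \alpha_s(\SD)\sum_i\frac{t_i\,\psi_i}{(1+|k_i|)^{d+1}}\qquad(t\in\Omega).$$
The series converges absolutely and uniformly in $\Hol_s$. So $u_{s,\eta}:\Omega\to\Hol_s$ is continuous and bounded by $C\eta$.

\begin{lem}\label{Linear}
Let $0<\delta\le1$. There is a linear map $Y\mapsto b_Y$ from $\Hol_{s+\delta}$ to $L^1(\Prob)$ such that
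$$\|b_Y\|_{L^1}\le C\,\eta^{-1}\delta^{-2d-1}\,\|Y\|_{s+\delta}$$
and, for every continuously differentiable function $F$ on $\Hol_s$,
$$\int_\Omega dF(u_{s,\eta})\,Y\ d\Prob=\int_\Omega F(u_{s,\eta})\ b_Y\ d\Prob .$$
\end{lem}
\begin{proof}
Write $\cosh(s\SD)Y=\sum_iW_i\psi_i$. Shifting the contour in the formula for the Fourier coefficients of $Y$ gives $|W_i|\le2e^{-\delta|k_i|}\|Y\|_{s+\delta}$. By (\ref{KeyId}),
$$Y=\sum_i\tau_i\,\frac{\partial u_{s,\eta}}{\partial t_i},\qquad\tau_i=\eta^{-1}(1+|k_i|)^{d+1}W_i ,$$
with absolute convergence in $\Hol_s$. Here $\sum_i|\tau_i|\le C\eta^{-1}\delta^{-2d-1}\|Y\|_{s+\delta}$. Integration by parts in each $t_i$ proves the lemma with $b_Y=-\sum_i\tau_i\,\rho'(t_i)/\rho(t_i)$.
\end{proof}

\section{Some analysis on diffeomorphism groups}

The following measures take the place of the convolution kernels of the finite dimensional theory.

\begin{thm}\label{Kernel}
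Let $0<\eta\le r\le r_0/2$. There are a compact set $S\subset\widehat G$, a probability measure $\mu$ on $S$, and a linear map $X\mapsto\nu_X$ from $\g_{2r}$ to the signed measures on $S$, with the following properties.
\begin{itemize}
\item[(a)] Every $h\in S$ extends holomorphically to $\Tube_r$, and $|h-\id|\le\eta$ there.
\item[(b)] For $X\in\g_{2r}$ one has $X\mu=\nu_X$ and $\|\nu_X\|\le C\,\eta^{-1}r^{-2d-1}\|X\|_{2r}$.
\end{itemize}
\end{thm}
\begin{proof}
Put
$$s_j=r(1+2^{-j}),\qquad\delta_j=2^{-j-1}r,\qquad\eta_j=c_1\,4^{-j}\eta ,$$
so that $s_0=2r$ and $s_{j-1}=s_j+2\delta_j$. The constant $c_1$ is chosen so small, independently of $r$ and $\eta$, that Lemma \ref{Flow} gives the bounds below. For $j\ge1$ let $u_j=u_{s_j+\delta_j,\,\eta_j}(t^{(j)})$, where the $t^{(j)}\in\Omega$ are independent with law $\Prob$. Let $\varphi_j^\tau$ be the flow of $pu_j$, and set $h_j=\varphi_j^1$.

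The map $h_j$ sends $\Tube_{s_j}$ into $\Tube_{s_{j-1}}$, with
$$|h_j-\id|\le2^{-j}\eta,\qquad|Dh_j-1|\le2^{-j-2}.$$
Thus $H_j=h_1\circ\dots\circ h_j$ is defined on $\Tube_{s_j}$, where $|H_j-\id|\le\eta$ and $|DH_j-1|\le\frac12$. It follows that $|H_{j+1}-H_j|\le2^{-j}\eta$ on $\Tube_r$. So $H_j$ converges on $\Tube_r$, uniformly in all parameters. The limit $h$ is a diffeomorphism of $\T^d$ which embeds the closed manifold $M$ in itself, and hence $h\in\widehat G$. In the same way $h=H_j\circ h_{>j}$, where $h_{>j}\in\widehat G$ depends only on the $u_i$ with $i>j$.

The map $\Omega^\N\to\widehat G$ defined by $h$ is continuous. Let $S$ be its image and $\mu$ the image of $\Prob^\N$. Then (a) holds.

For (b), define $Y_j\in\g_{s_{j-1}}$ by $Y_1=X$ and
$$Y_{j+1}=h_j^*Y_j-\int_0^1(\varphi_j^\tau)^*Y_j\ d\tau .$$
The field $Y_j$ is linear in $X$ and depends only on $u_1,\dots,u_{j-1}$. By Lemma \ref{Flow}, $\|Y_{j+1}\|_{s_j}\le2^{-j}\|Y_j\|_{s_{j-1}}$. Therefore
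\begin{equation}\label{Decay}
\|Y_j\|_{s_{j-1}}\le2^{-j(j-1)/2}\,\|X\|_{2r}.
\end{equation}

Let $f$ be a cylinder function. With $H_0=\id$ set
$$A_j=\frac{d}{d\eps}\Big|_{\eps=0}f\big(H_{j-1}\circ\varphi^\eps_{Y_j}\circ h_j\circ h_{>j}\big).$$
Then $A_1=(Xf)(h)$, and $A_j\to0$ uniformly by (\ref{Decay}). On $M$ we have $pY_j=Y_j$, so the variation of constants formula gives
$$\frac{d}{d\eps}\Big|_{\eps=0}\varphi^1_{p(u_j+\eps Y_j)}=Dh_j\cdot\int_0^1(\varphi_j^\tau)^*Y_j\ d\tau\qquad\text{on }M .$$
On the other hand, the derivative of $\varphi^\eps_{Y_j}\circ h_j$ at $\eps=0$ is $Dh_j\cdot h_j^*Y_j$. The difference of the two is $Dh_j\cdot Y_{j+1}$. Hence
$$A_j-A_{j+1}=\frac{d}{d\eps}\Big|_{\eps=0}f\big(H_{j-1}\circ\varphi^1_{p(u_j+\eps Y_j)}\circ h_{>j}\big),$$
which is the derivative of $f(h)$ with respect to $u_j$ in the direction $Y_j$.

Since $Y_j$ does not depend on $u_j$, we may fix all other variables and apply Lemma \ref{Linear} to $t^{(j)}$, with $s=s_j+\delta_j$ and $\delta=\delta_j$. Summing over $j$ we obtain
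$$\int Xf\ d\mu=\int_{\Omega^\N}f(h)\,B_X\ d\Prob^\N,\qquad B_X=\sum_{j\ge1}b_{Y_j}(t^{(j)}).$$
By (\ref{Decay}) the series converges in $L^1$, and
$$\|B_X\|_{L^1}\le C\eta^{-1}r^{-2d-1}\|X\|_{2r}\sum_{j\ge1}2^{(2d+3)j}\,2^{-j(j-1)/2}.$$
Let $\nu_X$ be the image of $B_X\,\Prob^\N$.
\end{proof}

\subsection{Convolution across scales}

Fix $q\in\N$ and $0<\eps\le\frac12$, and set $r_j=8^{-j}r_0$. For $j\ge1$ let $\mu_j$ and $S_j$ be given by Theorem \ref{Kernel} with $r=r_j$ and $\eta=\eps r_j^{q+2}$. Put
$$\lambda_J=\mu_1*\dots*\mu_J,\qquad\Sigma_J=S_1\cdots S_J,\qquad\Sigma_0=\{\id\}.$$

\begin{lem}\label{Support}
Let $H\in\Sigma_j$. Then $H^*$ maps $\g_{r_j/2}$ to $\g_{2r_{j+1}}$ with norm at most $2$. Moreover $\|H-\id\|_{C^q(\T^d)}\le C_q\,\eps$, where $C_q$ is independent of $j$ and $\eps$.
\end{lem}
\begin{proof}
Write $H=H_j$, where $H_i=h_1\circ\dots\circ h_i$ and $h_i\in S_i$. Cauchy's inequality gives $|Dh_i-1|\le2\eps r_i$ on $\Tube_{r_i/2}$. As $h_i$ is real on $\T^d$, it follows that $|\operatorname{Im}h_i(z)|\le(1+2\eps r_i)|\operatorname{Im}z|$ there. Since $\prod_i(1+2\eps r_i)<\frac32$, the map $H_j$ is holomorphic on $\Tube_{r_j/3}$, where $|DH_j-1|\le\frac12$ and $|\operatorname{Im}H_j(z)|\le\frac32|\operatorname{Im}z|$. This proves the first claim, because $2r_{j+1}=r_j/4$.

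On $\Tube_{r_i/4}$ we have $|H_i-H_{i-1}|=|H_{i-1}\circ h_i-H_{i-1}|\le2\eps r_i^{q+2}$. By Cauchy's inequality the $C^q$--norm of this difference on $\T^d$ is at most a constant times $\eps r_i^2$. Now sum over $i$.
\end{proof}

In the next two statements $a=q+2d+3$, and $C_m$ may depend on $m$, $q$ and $\eps$.

\begin{lem}\label{Higher}
Let $X_1,\dots,X_m\in\g_{r_j/2}$ and $J\ge j+m$. Then $X_m\cdots X_1\lambda_J$ exists, is carried by $\Sigma_J$, and satisfies
$$\|X_m\cdots X_1\lambda_J\|\le C_m\,r_j^{-ma}\prod_{i=1}^m\|X_i\|_{r_j/2}.$$
\end{lem}
\begin{proof}
Let $\kappa$ be any signed measure on $\Sigma_i$, and let $X\in\g_{r_i/2}$. The field $H^*X\in\g_{2r_{i+1}}$ depends continuously on $H\in\Sigma_i$, by Vitali's theorem and the preceding proof. With $\nu$ the linear map belonging to $\mu_{i+1}$, Lemma \ref{Rules} gives
$$X(\kappa*\mu_{i+1}*\dots*\mu_J)=\kappa'*\mu_{i+2}*\dots*\mu_J,\qquad\kappa'=\int\delta_H*\nu_{H^*X}\ d\kappa(H).$$
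The measure $\kappa'$ is carried by $\Sigma_{i+1}$, and $\|\kappa'\|\le C\eps^{-1}r_{i+1}^{-a}\|X\|_{r_i/2}\|\kappa\|$. Start with $\kappa=\lambda_j$, where $\lambda_0=\delta_{\id}$, and apply this for $i=j,\dots,j+m-1$.
\end{proof}

For $u\in C^\infty(\T^d,\R^d)$ set $|u|_l=\sum_k(1+|k|)^l|\hat u(k)|$. These norms define the $C^\infty$--topology.

\begin{prop}\label{Uniform}
Let $u_1,\dots,u_m$ be trigonometric polynomials and $X_i=pu_i$. For all sufficiently large $J$ the measure $X_m\cdots X_1\lambda_J$ exists, is carried by $\Sigma_J$, and satisfies
$$\|X_m\cdots X_1\lambda_J\|\le C_m\prod_{i=1}^m|u_i|_{ma+1}.$$
Only the lower bound for $J$ depends on the degrees of the $u_i$.
\end{prop}
\begin{proof}
Split a trigonometric polynomial as a finite sum $u=\sum_{j\ge0}u^{(j)}$. Here $u^{(0)}$ contains the frequencies $|k|\le r_0^{-1}$, and $u^{(j)}$ those with $r_{j-1}^{-1}<|k|\le r_j^{-1}$. Then
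$$\|pu^{(j)}\|_{r_j/2}\le C_l\,r_j^{\,l}\,|u|_l .$$
Expand $X_m\cdots X_1\lambda_J$ accordingly. To the term with indices $j_1,\dots,j_m$ apply Lemma \ref{Higher} with $j=\max_ij_i$. For $l=ma+1$ its norm is at most
$$C_m\,r_j^{-ma}\prod_ir_{j_i}^{\,l}|u_i|_l\ \le\ C_m\prod_ir_{j_i}|u_i|_l ,$$
and this is summable over all indices.
\end{proof}

\section{Proof of the Density Theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $v\in E$ and $\delta>0$. By continuity there is a $C^q$--neighborhood of $\id$, for some $q$, on which $\|\pi(g)v-v\|\le\delta$. By Lemma \ref{Support} we can choose $\eps$ such that this neighborhood contains the restrictions to $M$ of all $\Sigma_J$. Then
$$\|\Pi(\lambda_J)v-v\|\le\delta,\qquad\|\Pi(\kappa)v\|\le(\|v\|+\delta)\,\|\kappa\|$$
for all $J$ and all signed measures $\kappa$ on $\Sigma_J$.

Fix a free ultrafilter on $\N$. As $E$ is reflexive, bounded sequences converge weakly along it. For $m\ge0$ and trigonometric polynomials $u_i$, Proposition \ref{Uniform} therefore allows us to define the weak limit
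$$w_m(u_m,\dots,u_1)=\lim_J\ \Pi\big((pu_m)\cdots(pu_1)\lambda_J\big)v .$$
The vector $w=w_0$ satisfies $\|w-v\|\le\delta$. We show that it is smooth.

Each $w_m$ is multilinear and bounded by a multiple of $\prod_i|u_i|_{ma+1}$. It thus extends continuously to $C^\infty(\T^d,\R^d)^m$. Write $\mathbf u=(u_m,\dots,u_1)$. Bounded operators are weakly continuous, so (\ref{Integrated}) passes to the limit:
\begin{equation}\label{Limit}
\pi(\varphi^t_{pu})\,w_m(\mathbf u)-w_m(\mathbf u)=\int_0^t\pi(\varphi^\tau_{pu})\,w_{m+1}(u,\mathbf u)\ d\tau .
\end{equation}
By the continuity of $\pi$ and of flows, this extends from trigonometric polynomials to all smooth $u$ and $\mathbf u$.

Choose a continuous linear extension operator $\g\to C^\infty(\T^d,\R^d)$, and use it to regard $w_m$ as a continuous multilinear map on $\g^m$. Let $g_t$ be a smooth path in $G$ with logarithmic derivative $Y_t$. Approximate $Y_t$ uniformly by step functions. The corresponding paths consist of pieces $g\circ\varphi_Y^\tau$ and converge to $g_t$ in $G$, uniformly on compact intervals. Applying (\ref{Limit}) to each piece and passing to the limit, we get
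$$\pi(g_t)\,w_m(\mathbf X)-\pi(g_0)\,w_m(\mathbf X)=\int_0^t\pi(g_\tau)\,w_{m+1}(Y_\tau,\mathbf X)\ d\tau\qquad(\mathbf X\in\g^m).$$

Consider the continuous maps $\Phi_m(g,\mathbf X)=\pi(g)w_m(\mathbf X)$ on $G\times\g^m$. They are multilinear in $\mathbf X$, and the derivative of $\Phi_m$ in $g$ along the left invariant field $Y$ is $\Phi_{m+1}(g,Y,\mathbf X)$. Hence all $\Phi_m$ are of class $C^1$, and by induction they are of class $C^l$ for every $l$. In particular, the orbit map $\Phi_0$ of $w$ is smooth.
\end{proof}

\begin{cor}\label{FiniteOrder}
Every continuous unitary representation of $\Diff(M)$ is an orthogonal sum of representations each of which is continuous in the $C^l$--topology for some finite $l$. An irreducible one is itself continuous in some $C^l$--topology.
\end{cor}
\begin{proof}
Let $E_l$ be the space of vectors whose orbit map is $C^l$--continuous at $\id$. It is closed because $\pi$ is unitary, and invariant because conjugations are $C^l$--continuous. The $E_l$ increase with $l$, so it suffices to show that their union contains $E^\infty$.

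If $w\in E^\infty$, then $\|d\pi(Y)w\|\le C\|Y\|_{C^l}$ for some $l$ and $C$. Let $g$ be $C^{l+1}$--close to $\id$. Projecting the straight segment from $\id$ to $g$ onto $M$ gives a path whose logarithmic derivative has $C^l$--norm $O(\|g-\id\|_{C^{l+1}})$. Integration along this path shows that $w\in E_{l+1}$.
\end{proof}

\begin{cor}\label{Projective}
For a continuous projective unitary representation of $\Diff(M)$ on a Hilbert space $\mathcal H$, the rays with smooth orbit map are dense in $\mathbb P(\mathcal H)$.
\end{cor}
\begin{proof}
Conjugation defines a continuous orthogonal representation on the selfadjoint Hilbert--Schmidt operators. This space contains $\mathbb P(\mathcal H)$ as the submanifold of rank one projections. Given such a projection $P$, choose a smooth vector $T$ close to $P$. Its Riesz projection $P'$ for the part of the spectrum near $1$ has rank one and is close to $P$. On a conjugation invariant neighborhood of $\mathbb P(\mathcal H)$, the map $T\mapsto P'$ is real analytic and equivariant. So the orbit map of $P'$ is smooth.
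\end{proof}

\begin{rem}
Reflexivity was used only to form the weak limits, and we do not know whether it can be dropped. As our measures live on analytic diffeomorphisms, the proof does not cover compactly supported diffeomorphisms of open manifolds.
\end{rem}

\section{A Related Problem: Continuous Cohomology}\label{Related}

From now on $M=\T^1=S^1$ and $p=1$. Let $\GW=\Diff_+^\omega(S^1)$, and let $K$ be the subgroup of rotations.

The lifts to $\R$ of the elements of $\GW$ form an open convex subset of $\id+C^\omega(S^1)$, where $C^\omega(S^1)=\varinjlim\Hol_r$. This defines the analytic topology, in which $\GW$ is a topological group \cite{leslie,ds}. The sets of lifts $\id+u$ with $\|u\|_{1/l}\le l$ and $1+u'\ge1/l$ give a sequence of compact subsets of $\GW$. It determines the topology, and every compact set lies in one of its members. The analogous statement holds for the powers of $\GW$. On compact sets the analytic and the $C^\infty$--topology agree.

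Let $C^n$ be the space of continuous real functions on $(\GW)^{n+1}$ which are invariant under simultaneous left translation. With the coboundary
$$(\delta c)(g_0,\dots,g_{n+1})=\sum_i(-1)^ic(g_0,\dots,\widehat{g_i},\dots,g_{n+1})$$
these spaces compute $H^*_{\mathrm{cont}}(\GW,\R)$. For compact convergence $C^n$ is a Fr\'echet space. Its dual consists of the compactly supported measures on $(\GW)^{n+1}/\GW\cong(\GW)^n$. We write $\partial$ for the transpose of $\delta$.

\subsection{The van Est map}

A \emph{basic $n$--cochain} is a continuous alternating $n$--form $\omega$ on $\g$ which is rotation invariant and vanishes if one argument is $\partial_x$. If $\sigma$ is a smooth family of diffeomorphisms, its logarithmic derivative $\theta$ is a $\g$--valued $1$--form on the parameter space. The Lie algebra differential is characterized by $\theta^*d\omega=d\,\theta^*\omega$.

For $g=(g_0,\dots,g_n)$ choose lifts $f_i$ of $g_i^{-1}$, and define
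$$\sigma_g(t)=\Big(\sum_it_if_i\Big)^{-1},\qquad\theta_g=-\Big(\sum_if_i\,dt_i\Big)\circ\sigma_g(t)$$
on the standard simplex $\triangle^n$. Here $\theta_g$ is the logarithmic derivative of $\sigma_g$. Modulo right multiplication by $K$, the simplex $\sigma_g$ depends only on the cosets $g_iK$. It is compatible with left translations and with faces. Thus
$$I\omega(g)=\int_{\triangle^n}\theta_g^*\omega$$
is a chain map from basic cochains to $C^*$. The same formula defines a smooth cochain on $\Diff_+(S^1)$.

By the theorem of Gelfand and Fuks, the cohomology of the basic cochains is
$$H^*(\g,K)=\R[e,\gv]/(e\cdot\gv),$$
and $I$ takes the two generators to the Euler and Godbillon--Vey classes \cite{gf,fuks,haefliger}. We have to show that $I$ induces a ring isomorphism.

Let $L_n^\infty$ and $L_n^\omega$ be the spaces of smooth, respectively analytic, alternating functions on $(S^1)^n$. They are completions of the exterior powers of $\g$ and of its analytic subalgebra, and the Lie algebra boundary $\partial$ extends to them. In both cases let $L^K$ be the subcomplex of rotation invariants, and put
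$$\bar L_n=L_n^K/(\partial_x\wedge L^K_{n-1}).$$
The basic cochains form the dual of the Fr\'echet--Schwartz complex $\bar L^\infty$. Their cohomology is finite dimensional in each degree, so the differentials have closed range and $H^n(\g,K)$ is dual to $H_n(\bar L^\infty)$. By Proposition \ref{GF} in the appendix, $H_n(\bar L^\omega)=H_n(\bar L^\infty)$.

\subsection{Smoothing of cochains}

Let $R>0$ and $m\in\N$. Choose $j$ with $r_j/2<R$, and put $\lambda=dk*\lambda_{j+m}$, where $dk$ is the Haar probability measure of $K$ and $q,\eps$ are arbitrary. Then $\lambda$ is left $K$--invariant and carried by the compact set $K\Sigma_{j+m}\subset\GW$. By Lemmas \ref{Rules} and \ref{Higher}, for $l\le m$ and $X_i\in\Hol_R$ the measure $X_l\cdots X_1\lambda$ exists, is carried by the same set, and has norm $O(\prod_i\|X_i\|_R)$. For $c\in C^n$ define
$$c^\lambda(g_0,\dots,g_n)=\int c(g_0h_0,\dots,g_nh_n)\ d\lambda(h_0)\cdots d\lambda(h_n).$$
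This cochain depends only on the cosets $g_iK$, and $(\delta c)^\lambda=\delta(c^\lambda)$. The prism construction gives
\begin{equation}\label{Prism}
c^\lambda-c=\delta Pc+P\delta c,
\end{equation}
where
$$Pc(g_0,\dots,g_{n-1})=\sum_i(-1)^i\int c(g_0,\dots,g_i,g_ih_i,\dots,g_{n-1}h_{n-1})\ d\lambda^{\otimes n}(h).$$

Let $B$ be a simplex or a cube. Call a smooth family $\sigma:B\to\GW$ \emph{regular} if the components $\theta_i$ of its logarithmic derivative are smooth maps $B\to\Hol_{2R}$. Write $\sigma^*c^\lambda$ for the function $c^\lambda(\sigma(y_0),\dots,\sigma(y_n))$ on $B^{n+1}$.

\begin{lem}\label{Regular}
If $\sigma$ is regular, then $\sigma^*c^\lambda$ is of class $C^m$. There are a constant $C$ and a compact set $Q$, independent of $c$, with
$$\|\sigma^*c^\lambda\|_{C^m}\le C\sup_Q|c|.$$
If $\sigma$ and its logarithmic derivative depend continuously on a parameter in a compact space, then $C$ and $Q$ can be chosen uniformly, and $\sigma^*c^\lambda\in C^m$ depends continuously on the parameter.
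\end{lem}
\begin{proof}
Tested against cylinder functions,
$$\frac{\partial}{\partial y_i}\big(\delta_{\sigma(y)}*\kappa(y)\big)=\delta_{\sigma(y)}*\Big(\theta_i(y)\,\kappa(y)+\frac{\partial\kappa}{\partial y_i}(y)\Big).$$
Hence each derivative of $\delta_{\sigma(y)}*\lambda$ of order at most $m$ is a finite sum of measures $\delta_{\sigma(y)}*X_l\cdots X_1\lambda$, where $l\le m$ and the $X_i$ are derivatives of components of $\theta$. This proves the assertions if $c$ is replaced by a sum of products of cylinder functions, with $Q=(\sigma(B)K\Sigma_{j+m})^{n+1}$. Such functions are dense in $C(Q)$.
\end{proof}

For a function $b$ on $B^{n+1}$, let $Ab$ be the $n$--form on $B$ obtained by applying $d$ in each of the last $n$ variables and restricting to the diagonal. Thus $A(b_0\otimes\dots\otimes b_n)=b_0\,db_1\wedge\dots\wedge db_n$, and $A\delta b=dAb$.

Assume $m\ge n+2$. The proof of Lemma \ref{Regular} and the left invariance of $c$ show that $A(\sigma^*c^\lambda)=\theta^*(Dc^\lambda)$, where
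$$Dc^\lambda(X_1,\dots,X_n)=\sum_{\tau\in\mathfrak S_n}\sgn(\tau)\int c\ \,d\big(\lambda\otimes X_{\tau(1)}\lambda\otimes\dots\otimes X_{\tau(n)}\lambda\big).$$
This is an alternating form on $\Hol_R$, and its norm is bounded by a multiple of the supremum of $|c|$ over a fixed compact set. It is basic, because $\lambda$ is left $K$--invariant. By Fourier expansion it can be paired with every element of $L_n^\omega$ that is holomorphic on $\Tube_{2R}^{\,n}$.

For trigonometric polynomials $X_i$, the family $\varphi_{X_0}^{y_0}\circ\dots\circ\varphi_{X_n}^{y_n}$ is regular on a small cube. Applying $A\delta=dA$ to it, we find
\begin{equation}\label{Chain}
d\,Dc^\lambda=D(\delta c)^\lambda
\end{equation}
on trigonometric polynomials, and hence on all chains holomorphic on $\Tube_{2R}^{\,n+1}$.

\begin{prop}\label{Boundary}
Let $n\ge1$, and let $z\in(C^n)'$ satisfy $\partial z=0$. If $\langle I\omega,z\rangle=0$ for all closed basic $n$--cochains $\omega$, then $z\in\partial(C^{n+1})'$.
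\end{prop}
\begin{proof}
Represent the points in the support of $z$ by tuples $g$ with $g_0=\id$. These form a compact set. So the forms $\theta_g$ take their values in one space $\Hol_r$ and depend continuously on $g$, once lifts are chosen locally. Integrating the $n$--th exterior power of $\theta_g$ over $\triangle^n$ and against $z$, and averaging over $K$, we obtain a chain $\zeta\in\bar L_n^\omega$ with $\langle\omega,\zeta\rangle=\langle I\omega,z\rangle$ for all basic $\omega$.

As $I$ is a chain map, $\zeta$ is a cycle. By assumption it is a boundary in $\bar L^\infty$. Proposition \ref{GF} gives $\zeta=\partial\xi$ with $\xi\in\bar L^\omega_{n+1}$.

Now choose $R$ so small that all $\sigma_g$ with $g$ in the support of $z$ are regular, and that the finitely many analytic chains representing the equation $\zeta=\partial\xi$ are holomorphic for $|\operatorname{Im}x_i|<2R$. Let $\lambda$ belong to $R$ and $m=n+2$. For $c\in C^n$, we write $\approx$ for equality up to an error of at most $C\sup_Q|\delta c|$, with $C$ and the compact set $Q$ independent of $c$. We claim that
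$$\langle c,z\rangle\ \approx\ \langle c^\lambda,z\rangle\ \approx\ \langle Dc^\lambda,\zeta\rangle\ =\ \langle D(\delta c)^\lambda,\xi\rangle\ \approx\ 0 .$$
The first step follows from (\ref{Prism}) and $\partial z=0$. The third is (\ref{Chain}), and the fourth is the bound for $D$.

For the second step apply Lemma \ref{Models} to $b=\sigma_g^*c^\lambda$. If $d_ig$ denotes the tuple $g$ with $g_i$ omitted, this gives
$$c^\lambda(g)-\int_{\triangle^n}\theta_g^*Dc^\lambda=T_n\big(\sigma_g^*(\delta c)^\lambda\big)+\sum_i(-1)^i\,T_{n-1}\big(\sigma_{d_ig}^*c^\lambda\big).$$
By Lemma \ref{Regular} the first term on the right is $\approx0$, uniformly in $g$. The remaining terms are the values at $d_ig$ of a single left invariant function, which is continuous on the compact set of faces. Their alternating sum integrates to zero against $z$, since $\partial z=0$ as a measure. This proves the claim.

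Thus $\delta c\mapsto\langle c,z\rangle$ is a well defined continuous functional on $\delta C^n$. Any Hahn--Banach extension $y$ of it to $C^{n+1}$ satisfies $\partial y=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cohomology}]
Degree zero is trivial. For $n\ge1$, Proposition \ref{Boundary} describes the boundaries in $(C^n)'$ as the cycles annihilated by finitely many cocycles $I\omega$. They therefore form a weak--$*$ closed subspace. An operator between Fr\'echet spaces has closed range if its transpose has weak--$*$ closed range \cite[Theorem 26.3]{mv}. So every $\delta$ has closed range.

Let $c\in C^n$ be a cocycle. It vanishes on boundaries, that is, on the cycles annihilated by all $I\omega$ with $\omega$ closed. By linear algebra it agrees on all cycles with one such $I\omega$. Then $c-I\omega$ lies in the closure of $\delta C^{n-1}$, and so it is a coboundary. Hence $I$ is surjective in cohomology.

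Next let $c$ be a smooth cocycle on $\Diff_+(S^1)$ which depends only on the cosets $g_iK$. Differentiation at the identity defines a closed basic cochain $Dc$ with $A(\sigma^*c)=\theta^*Dc$. We claim that $Dc$ is exact if $c=\delta b$ on $\GW$ for some $b\in C^{n-1}$. Let $\zeta\in\bar L_n^\omega$ be a cycle, and choose $R$ and $\lambda$ for $\zeta$ as above. By (\ref{Prism}), $c=\delta(b^\lambda-Pc)$. The cochain $Pc$ is smooth and depends only on cosets. With (\ref{Chain}) we obtain
$$\langle Dc,\zeta\rangle=\langle Db^\lambda-DPc,\partial\zeta\rangle=0 .$$
By Proposition \ref{GF} every class in $H_n(\bar L^\infty)$ has an analytic representative, and the claim follows.

Since $DI\omega=\omega$, the claim shows that $I$ is injective in cohomology. Finally, $A$ turns cup products of alternating cochains into exterior products, so $D(I\omega\cup I\omega')=\omega\wedge\omega'$. For closed $\omega,\omega'$, surjectivity gives a closed $\omega''$ such that $I\omega\cup I\omega'-I\omega''$ is a coboundary. The claim then yields $[\omega'']=[\omega\wedge\omega']$. Thus $I$ is a ring isomorphism.
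\end{proof}

\begin{rem}
Theorem \ref{Cohomology} concerns continuous cochains. It does not decide whether the powers of $e$ remain nonzero in the real cohomology of $\Diff^\omega_+(S^1)$ as a discrete group. For recent work on analytic cycles see \cite{kmm}.
\end{rem}

\begin{appendix}
\section{Two Homological Comparisons}

\begin{prop}\label{GF}
The inclusions $L^\omega\to L^\infty$ and $\bar L^\omega\to\bar L^\infty$ induce isomorphisms in homology.
\end{prop}
\begin{proof}
Up to a constant, $\partial f$ is the alternation of
$$\big((\partial_1-\partial_2)f\big)(x_1,x_1,x_2,\dots,x_{n-1}).$$
Cartan's formula says that $\partial(X\wedge f)+X\wedge\partial f$ is, up to sign, the Lie derivative of $f$ along $X$. Both formulas are local, so they apply to germs.

We first show that $\mathcal Q=L^\infty/L^\omega$ is acyclic. Let $\mathcal S$ be the sheaf of smooth modulo analytic functions on $(S^1)^n$. The sheaf of analytic functions has no higher cohomology on open sets \cite{cartan,grauert}, and hence none on compact sets. A section of $\mathcal S$ over a compact set therefore lifts to a smooth germ, which extends globally. So $\mathcal S$ is soft, and $\mathcal Q_n$ is its space of alternating global sections.

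Let $N_j\subset(S^1)^n$ be the closed set of points with at most $j$ distinct coordinates, and let $F_j\mathcal Q_n$ consist of the sections vanishing near $N_j$. The $F_j\mathcal Q$ are subcomplexes, with $F_0\mathcal Q=\mathcal Q$ and $F_n\mathcal Q_n=0$. The filtration is finite in each degree, so it suffices to show that every quotient $F_{j-1}\mathcal Q/F_j\mathcal Q$ is acyclic.

By softness, this quotient consists of the compactly supported alternating sections of $\mathcal S$ over $N_j\setminus N_{j-1}$. Assigning to a point the set of its coordinates makes $N_j\setminus N_{j-1}$ a finite cover of the manifold $B_j$ of $j$--element subsets of $S^1$. Taking alternating parts of direct images, we obtain a complex $\mathcal F_\bullet$ of soft sheaves on $B_j$ with $F_{j-1}\mathcal Q/F_j\mathcal Q=\Gamma_c(B_j,\mathcal F_\bullet)$.

The stalk of $\mathcal F_\bullet$ at a set $V\in B_j$ is a direct summand of the complex of alternating germs of $\mathcal S$ along $V^n$. Indeed, $\partial$ respects the decomposition of $V^n$ according to the set of coordinates which occur. Let $X$ be the germ along $V$ which equals $(x-v)\partial_x$ near each $v\in V$. In coordinates centered at a point of $V^n$, the Lie derivative along $X$ is $\sum_ix_i\partial_i-n$. On germs vanishing to order greater than $n$, this operator has the inverse
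$$f\ \mapsto\ \int_0^1\tau^{-n-1}f(\tau x)\ d\tau ,$$
which preserves both smoothness and analyticity. Polynomials are analytic, so the Lie derivative is invertible on germs of $\mathcal S$. It is also homotopic to zero. Hence $\mathcal F_\bullet$ is exact.

Let $\mathcal Z_n\subset\mathcal F_n$ be the sheaf of cycles. The exact sequences $0\to\mathcal Z_{n+1}\to\mathcal F_{n+1}\to\mathcal Z_n\to0$ give
$$H^1_c(B_j,\mathcal Z_n)=H_c^{1+j}(B_j,\mathcal Z_{n+j})=0,$$
because $\dim B_j=j$. Therefore $\Gamma_c(B_j,\mathcal F_\bullet)$ is exact. This proves the first assertion.

Averaging over $K$ shows that $(L^\omega)^K\to(L^\infty)^K$ also induces an isomorphism. On $L^K$ the operator $\partial_x\wedge$ anticommutes with $\partial$. Its kernel equals its image, as one sees by contracting with the mean value. We obtain exact sequences of complexes
$$0\to\bar L_{\bullet-1}\to L_\bullet^K\to\bar L_\bullet\to0 .$$
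The homology of the mapping cone of $\bar L^\omega\to\bar L^\infty$ is thus periodic with period two. It vanishes in negative degrees, and hence in all degrees.
\end{proof}

Let $v_0,\dots,v_n$ be the vertices of $\triangle^n$. For a function $b$ on a power of $\triangle^n$, let $d_i^*b$ be its restriction to the same power of the $i$--th face. The next lemma is an instance of the method of acyclic models.

\begin{lem}\label{Models}
For $0\le n<m$ there are bounded linear functionals $T_n$ on $C^m((\triangle^n)^{n+2})$ such that, for all $b\in C^m((\triangle^n)^{n+1})$,
$$b(v_0,\dots,v_n)-\int_{\triangle^n}Ab\ =\ T_n(\delta b)+\sum_i(-1)^i\,T_{n-1}(d_i^*b).$$
\end{lem}
\begin{proof}
Take $T_{-1}=0$ and $T_0=0$. For $n\ge1$ denote the left hand side by $E_n(b)$, and put
$$\Lambda_n(b)=E_n(b)-\sum_i(-1)^iT_{n-1}(d_i^*b).$$
Stokes' theorem gives $E_n(\delta b')=\sum_i(-1)^iE_{n-1}(d_i^*b')$. Insert the induction hypothesis. The terms with $T_{n-2}$ cancel in pairs, and we obtain $\Lambda_n\circ\delta=0$. The operator $(sb)(y_1,y_2,\dots)=b(v_0,y_1,y_2,\dots)$ satisfies $\delta s+s\delta=\id$ in positive degrees. Hence $\Lambda_n(b)=\Lambda_n(s\delta b)$, and we may set $T_n=\Lambda_n\circ s$.
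\end{proof}
\end{appendix}

\end{document}
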